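\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Almost toric four-manifolds\\ up to symplectomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which closed symplectic four-manifolds admit an almost toric fibration, and show that two of them are symplectomorphic whenever some diffeomorphism matches the cohomology classes of their symplectic forms. This refines the diffeomorphism classification of Leung and Symington; the rational and ruled cases were already known. In particular, every almost toric K3 or Enriques surface is K\"ahler, which proves a conjecture of Leung and Symington in a stronger form.

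The key step is a maximum principle on singular affine spheres, which leads to a complex structure tamed by the symplectic form.
\end{abstract}

\section{Introduction}

An almost toric fibration of a symplectic four-manifold is a Lagrangian torus fibration with only toric and nodal singularities. The notion is due to Symington~\cite{Sy}, and Leung and Symington~\cite{LS} listed the closed smooth manifolds that carry such a fibration for some symplectic form. Their theorem does not say which forms occur. For the K3 surface they conjectured that all the forms that occur are weakly deformation equivalent, that is, related by diffeomorphisms and paths of symplectic forms.

Our main result (Theorem~\ref{main.thm}) classifies closed almost toric four-manifolds up to symplectomorphism. They are exactly the manifolds in Table~\ref{main.table}, and each is determined by its smooth structure together with the cohomology class of its symplectic form.

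\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|}
\hline
Base & Total space & Form & Condition on $[\omega]$\\
\hline\hline
with boundary & rational, or ruled over $T^2$ & any & $c_1\cdot[\omega]>0$\\
\hline
$S^2$ & K3 surface & K\"ahler & $(*)$\\
\hline
$\bR P^2$ & Enriques surface & K\"ahler & none\\
\hline
$T^2$ & $T^4$ & invariant & $(*)$\\
\hline
$T^2$ or & any other infranilmanifold & invariant & none\\
Klein bottle & with holonomy of order $\le2$ & & \\
\hline
\end{tabular}
\caption{Closed almost toric four-manifolds up to symplectomorphism. Condition $(*)$ says that $[\omega]$ vanishes on a nonzero class $f\in H_2(M;\bZ)$ with $f\cdot f=0$.}
\label{main.table}
\end{table}

The first row is a theorem of Li, Min and Ning~\cite{LMN}. They ask for the corresponding answer in the other cases, and suggest that every class should occur on the Enriques surface and on the torus bundles with $b^+=1$. For the K3 surface, almost toric fibrations of many K\"ahler forms are known, by hyperk\"ahler rotation (see \cite{LMN} for a density result of Y.-S.~Lin) and by the degenerations of Chakravarthy and Groman~\cite{CG}.

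The harder direction is to identify the total space of an arbitrary fibration. It is not known whether every symplectic form on the K3 surface is K\"ahler. The closest result is that of Hacking and Keating~\cite{HK}, who construct almost toric K3 surfaces with integral symplectic class from type III degenerations and prove that these are K\"ahler. We treat every fibration and every real class, by a different method.

\section{Background and results}

All manifolds are connected and the circle is $\bR/\bZ$. An almost toric fibration $\pi:(M,\omega)\to B$ is understood as in \cite[Definition 2.2]{LS}: its fibers are compact and connected, its regular fibers are Lagrangian, and its critical points are elliptic or nodal (focus-focus). After nodal slides, which do not change $(M,\omega)$, we may assume that each nodal fiber has one critical point. Its image is called a {\it node}.

Over the set $B_0$ of regular values there are local action-angle coordinates $(p,\theta)$, and the charts $p$ form an integral affine atlas. If a smooth section $s$ is given over part of $B_0$ and we measure the angles from it, then
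\begin{equation}\label{aa.eq}
\omega=dp_1\wedge d\theta_1+dp_2\wedge d\theta_2+\pi^*s^*\omega ,
\end{equation}
and a change of chart $p\mapsto Ap+\mathrm{const}$, with $A\in GL(2,\bZ)$, acts on the angles by $\theta\mapsto(A^{-1})^T\theta$.

We use the following two known results.

\begin{thm}[{\cite[Theorems 2.6, 6.7 and 6.10]{LS}}]\label{LS.thm}
Let $\pi:(M,\omega)\to B$ be an almost toric fibration of a closed four-manifold. If $B$ has boundary, then $M$ is a rational surface, a sphere bundle over $T^2$, or a blow-up of such a bundle. Otherwise $B$ is a sphere, projective plane, torus or Klein bottle with $12\chi(B)$ nodes. If $B=S^2$, then $M$ is diffeomorphic to the K3 surface and the monodromy group is $SL(2,\bZ)$.
\end{thm}

The assertion about monodromy comes from Moishezon's normal form for genus one Lefschetz fibrations.

\begin{prop}[{\cite{Sy}, \cite[Section 3]{LS}, \cite[Theorem 8.5]{Ev}}]\label{unique.prop}
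Any two nodes have isomorphic integral affine neighborhoods. Suppose two almost toric fibrations over an open disk have one node and induce the same integral affine structure. Then there is a symplectomorphism between them that covers the identity outside any given neighborhood of the node.
\end{prop}

\begin{rmk}\label{hol.rmk}
Let $\Theta$ be a holomorphic symplectic form on a complex surface. The fibers of a holomorphic function are Lagrangian for $\re\Theta$, and each nondegenerate critical point is nodal. Indeed, by Vey's Morse lemma~\cite{Vey} there are coordinates near such a point in which $\Theta=d\zeta_1\wedge d\zeta_2$ and the function depends only on $\zeta_1\zeta_2$.
\end{rmk}

\begin{defn}
Let $N$ be a simply connected nilpotent Lie group, $F$ a finite group of automorphisms of $N$, and $\Gamma\subset N\rtimes F$ a discrete, cocompact, torsion-free subgroup that maps onto $F$. Then $\Gamma\backslash N$ is an {\it infranilmanifold} with {\it holonomy} $F$. A differential form on it is {\it invariant} if its lift to $N$ is left-invariant.
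\end{defn}

Here is the main theorem. Condition $(*)$ is the one in Table~\ref{main.table}.

\begin{thm}\label{main.thm}
A closed symplectic four-manifold admits an almost toric fibration if and only if it is symplectomorphic to one of the following:
\begin{enumerate}
\item[(i)] a rational surface, a sphere bundle over $T^2$ or a blow-up of such a bundle, with a symplectic form satisfying $c_1\cdot[\omega]>0$;
\item[(ii)] a complex K3 surface with a K\"ahler form satisfying $(*)$;
\item[(iii)] a complex Enriques surface with any K\"ahler form;
\item[(iv)] the torus $T^4$ with an invariant symplectic form satisfying $(*)$;
\item[(v)] an infranilmanifold other than $T^4$, with holonomy of order at most two, with any invariant symplectic form.
\end{enumerate}
Furthermore, two closed almost toric four-manifolds $(M,\omega)$ and $(M',\omega')$ are symplectomorphic if and only if there is a diffeomorphism $\phi:M\to M'$ with $\phi^*[\omega']=[\omega]$.
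\end{thm}

The first consequence settles the conjecture at the end of \cite{LS}. The second confirms, for the manifolds in the list, the suggestion made in \cite{LMN}.

\begin{cor}\label{def.cor}
Any two almost toric K3 surfaces are weakly deformation equivalent, and so are any two almost toric Enriques surfaces.
\end{cor}

\begin{cor}\label{class.cor}
On the manifolds in (iii) and (v), every class in $H^2(M;\bR)$ of positive square contains a symplectic form admitting an almost toric fibration. On the K3 surface and $T^4$, a class of positive square contains such a form exactly when it satisfies $(*)$.
\end{cor}

Most of the work goes into showing that a fibration over $S^2$ or $\bR P^2$ has K\"ahler total space. There are two main steps.

The first (Proposition~\ref{positive.prop}) finds a positive closed one-form on $B_0$ with values in $T^*B_0$, a non-symmetric substitute for a Hessian metric. We use duality with positive currents, in the manner of Sullivan~\cite{Su} and Harvey and Lawson~\cite{HL}. An obstructing current turns out to be the Hessian of a convex function, which a maximum principle forces to be constant.

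The second (Theorem~\ref{tame.thm}) turns this form into a complex structure tamed by $\omega$. The idea of building a K3 surface from an affine sphere comes from mirror symmetry; see \cite{KS}. We insert the Ooguri--Vafa model~\cite{OV} at the nodes, as Gross and Wilson do in \cite{GW}, and remove the error using Donaldson's formulation in terms of triples of two-forms~\cite{Do2}. A recent preprint~\cite{OAI} announces a general deformation theorem for such triples. We do not use it, because our error is exponentially small.

\section{Neighborhood of a nodal fiber}\label{model.sec}

We describe the Ooguri--Vafa model (cf.~\cite[Section 3]{GW}) in the coordinates that we need. A quantity is {\it exponentially small} if it is $O(e^{-\delta/\eps})$ as $\eps\to0$, for some $\delta>0$.

\subsection{The Ooguri--Vafa forms}

Let $Y=\bR^2\times\bR/\bZ$, with Euclidean coordinates $y_1,y_2$ and $y_3=t$, and write $y_1+iy_2=\rho e^{i\varphi}$. The Green's function of $Y$ with pole at $0$ is
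\[
V=-\frac1{2\pi}\log\rho+V',\qquad
V'=\frac1\pi\sum_{n\ge1}K_0(2\pi n\rho)\cos(2\pi nt)\quad(\rho>0),
\]
where $K_0$ is the modified Bessel function. The function $V'$ and its derivatives decay exponentially as $\rho\to\infty$.

Over $Y-\{0\}$ there is a circle bundle with a connection $\vartheta$ such that $d\vartheta=*dV$. By the Gibbons--Hawking construction~\cite{GH}, adding one point over $0$ gives a smooth manifold $P$, and $P\to Y$ is the quadratic Hopf map near that point. For every constant $\lambda$ the forms
\[
\varpi_j=dy_j\wedge\vartheta+(V+\lambda)\,dy_k\wedge dy_l,\qquad (j,k,l)\text{ cyclic},
\]
are smooth and closed on $P$. Where $V+\lambda>0$, including the added point, they form a hyperk\"ahler triple, with
\[
\varpi_j\wedge\varpi_k=2\delta_{jk}(V+\lambda)\,dy_1\wedge dy_2\wedge dy_3\wedge\vartheta .
\]

Given $\eps>0$, put $\lambda=-\frac1{2\pi}\log\eps$ and $z=x_1+ix_2=\eps(y_1+iy_2)$. Then
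\[
W:=V+\lambda=W_0+V',\qquad W_0=-\frac1{2\pi}\log|z|.
\]
For small $\eps$, the function $W$ has a positive lower bound on $|z|\le1/2$ that is independent of $\eps$: where $\rho$ is large $V'$ is small, and elsewhere $V$ is bounded below while $\lambda$ is large. The forms $\sigma_j=\eps\varpi_j$ are
\begin{align*}
\sigma_1&=dx_1\wedge\vartheta+W\,dx_2\wedge dt,\\
\sigma_2&=dx_2\wedge\vartheta+W\,dt\wedge dx_1,\\
\sigma_3&=\eps\,dt\wedge\vartheta+\eps^{-1}W\,dx_1\wedge dx_2 .
\end{align*}
Since $\sigma_1+i\sigma_2=dz\wedge(\vartheta-iW\,dt)$, the function $z$ is holomorphic for the complex structure with holomorphic form $\sigma_1+i\sigma_2$. Its only critical point is the added point, which is nondegenerate. By Remark~\ref{hol.rmk}, $z$ is an almost toric fibration for $\sigma_1$ with one node.

\subsection{Action-angle coordinates}

Consider the forms on $\{\rho>0\}\subset Y$ whose coefficients have mean zero in $t$. For such a form $\beta$, let $\cH\beta$ be the mean zero $t$-primitive of the contraction $\iota_{\partial_t}\beta$. It contains no $dt$, and $d\cH\beta=\beta$ when $\beta$ is closed. Set
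\[
\vartheta'=\cH(*dV'),\qquad \vartheta_0=\vartheta-\vartheta',\qquad\text{so that}\quad d\vartheta_0=-\frac1{2\pi}d\varphi\wedge dt .
\]
On the plane $t=1/2$ we have $\partial_tV=0$, so $\vartheta$ is flat there. Choose a horizontal section $s$ over this plane. It is a section of $z$ with $s^*\sigma_1=0$. It is also horizontal for $\vartheta_0$, since the coefficients of $\vartheta'$ are sine series in $t$.

For each local branch of $\varphi$ the connection $\vartheta_0+\frac{\varphi}{2\pi}dt$ is flat. Its holonomy around the $t$-circle is a constant that does not depend on the branch. We make this holonomy trivial by adding a constant multiple of $dt$ to $\vartheta$. There are then circle-valued fiber coordinates, vanishing on $s$, with
\[
d\theta_1=\vartheta_0+\frac{\varphi}{2\pi}dt,\qquad\theta_2=t-\tfrac12 .
\]
Define
\begin{equation}\label{pu.eq}
\begin{aligned}
p_1&=x_1,& p_2&=-\tfrac1{2\pi}\im(z\log z-z),\\
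u_1&=-\tfrac1{2\pi}\re(z\log z-z),\qquad& u_2&=x_2 .
\end{aligned}
\end{equation}
Thus $dp_2=W_0\,dx_2-\frac\varphi{2\pi}dx_1$ and $du_1=W_0\,dx_1+\frac\varphi{2\pi}dx_2$. Let $\sigma_j^0$ be obtained from $\sigma_j$ by replacing $(\vartheta,W)$ with $(\vartheta_0,W_0)$. Substitution gives
\begin{equation}\label{sf.eq}
\begin{aligned}
\sigma_1^0&=dp_1\wedge d\theta_1+dp_2\wedge d\theta_2,\\
\sigma_3^0-i\sigma_2^0&=\eps^{-1}(du_1+i\eps\,d\theta_1)\wedge(du_2+i\eps\,d\theta_2).
\end{aligned}
\end{equation}

When $\varphi$ increases by $2\pi$, the functions $p_2,u_1,\theta_1$ become $p_2-p_1$, $u_1+u_2$ and $\theta_1+\theta_2$. Hence the one-form $u=u_1\,dp_1+u_2\,dp_2$ is single-valued. We also have the identity of quadratic forms
\begin{equation}\label{upos.eq}
du_1\,dp_1+du_2\,dp_2=W_0\,(dx_1^2+dx_2^2).
\end{equation}

\subsection{Cutting off}

\begin{lemma}\label{cut.lem}
Fix $0<r\le1/8$. For small $\eps$ there are closed forms $\tilde\sigma_j$ on $\{|z|<4r\}\subset P$, depending smoothly on $\eps$, with the following properties.
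\begin{enumerate}
\item They equal $\sigma_j$ for $|z|\le r$ and $\sigma_j^0$ for $|z|\ge2r$. For $|z|\ge r/2$, the difference $\tilde\sigma_j-\sigma_j^0$ and each of its derivatives in the coordinates $(x,\theta)$ is exponentially small.
\item The form $\tilde\sigma_1$ is symplectic. For this form $z$ is an almost toric fibration with one node, action coordinates $(p_1,p_2)$ and Lagrangian section $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $\sigma_j-\sigma_j^0$ is closed, is pulled back from $Y$, and has mean zero in $t$. Let $\chi(|z|)$ equal $1$ for $|z|\le r$ and $0$ for $|z|\ge2r$. For $z\ne0$ put
\[
\tilde\sigma_j=\sigma_j^0+d\bigl(\chi\,\cH(\sigma_j-\sigma_j^0)\bigr),
\]
and extend by $\sigma_j$. The decay of $V'$ gives the first assertion, and hence the nondegeneracy of $\tilde\sigma_1$.

The one-form $\cH(\sigma_1-\sigma_1^0)$ is a sine series in $t$ times $dx_2$. It vanishes on the fibers, so they stay Lagrangian. By Stokes' theorem the area of a cylinder joining two fibers is the same for $\tilde\sigma_1$ as for $\sigma_1^0$, so the action coordinates are the same. The one-form also vanishes along $s$, so $s$ is Lagrangian.
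\end{proof}

We write $X_\eps$ for $\{|z|\le3r\}$ with the symplectic form $\tilde\sigma_1$. In the coordinates $(p,\theta)$, its collar $2r\le|z|\le3r$ does not depend on $\eps$.

\section{Surgeries that preserve the total space}

\subsection{Regluing}

\begin{lemma}\label{reglue.lem}
Let $(Z_\tau,\omega_\tau)$ be a smooth one-parameter family of compact symplectic four-manifolds. Suppose each has a possibly singular Lagrangian fibration over a closed disk, with a Lagrangian section $s_\tau$, and that $H_2(Z_\tau;\bR)$ is spanned by the fiber class. Suppose also that collars of the boundaries are identified, smoothly in $\tau$, by symplectomorphisms matching the sections. Then, after shrinking the collars, these identifications extend to symplectomorphisms between the $Z_\tau$.
\end{lemma}

\begin{proof}
Trivialize the family smoothly, extending the given identifications. The $\omega_\tau$ become forms on one manifold $Z$ that agree near $\partial Z$. Each is exact, since it vanishes on the fiber class. A section meets a fiber once, so by duality it spans $H_2(Z,\partial Z;\bR)$. As $s_\tau-s_{\tau'}$ is a closed cycle,
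\[
\int_{s_\tau}(\omega_{\tau'}-\omega_\tau)=\int_{s_{\tau'}}\omega_{\tau'}-\int_{s_\tau}\omega_\tau=0 .
\]
Thus $\omega_{\tau'}-\omega_\tau$ vanishes in the compactly supported cohomology of the interior, and Moser's argument applies with compact support.
\end{proof}

The lemma applies to the family $X_\eps$, because $X_\eps$ retracts onto its nodal fiber.

\subsection{Splitting a cusp}

\begin{lemma}\label{cusp.lem}
Let $(M,\omega)\to B$ be a Lagrangian fibration of a closed four-manifold. Suppose that, locally on $B$, it is a holomorphic elliptic fibration with reduced irreducible fibers and $\omega$ is the real part of a holomorphic two-form. Then $(M,\omega)$ admits an almost toric fibration over $B$.
\end{lemma}

\begin{proof}
By Remark~\ref{hol.rmk} we only have to remove the cuspidal fibers. Near such a fiber choose a local holomorphic section. In a suitable coordinate $z$ on the base, the fibration and its two-form are the case $\tau=0$ of the Weierstrass family
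\[
y^2=x^3+(A(z)+\tau)x+z,\qquad\Theta_\tau=h(z)\,dz\wedge dx/y ,
\]
where $A(0)=0$ and $h$ has no zeros. For small $\tau>0$ the total space is smooth. No fiber is then cuspidal, since $A(z)+\tau$ and $z$ have no common zero. The section at infinity is Lagrangian for $\re\Theta_\tau$. The fiber class spans $H_2$, because at $\tau=0$ the total space retracts onto the cuspidal fiber.

Take an annulus in the base around the singular values, and let $p^\tau$ be action coordinates for $\re\Theta_\tau$ on its universal cover. The linear part of their monodromy is independent of $\tau$ and has order six, so $1$ is not an eigenvalue. We can therefore translate $p^\tau$, smoothly in $\tau$, to make the monodromy linear. The vector field $-(dp^\tau)^{-1}\partial_\tau p^\tau$ then descends to the annulus. For small $\tau$ its flow $\psi_\tau$ is defined on a smaller annulus and satisfies $p^\tau\circ\psi_\tau=p^0$.

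By \eqref{aa.eq}, $\psi_\tau$ lifts to a fiber-preserving symplectomorphism matching the sections. Use it to glue in the model with $\tau>0$. By Lemma~\ref{reglue.lem} this does not change $(M,\omega)$.
\end{proof}

\section{Almost toric manifolds: existence}

\subsection{K3 and Enriques surfaces}\label{K3.sec}

We first recall the period theory; see \cite[Chapter VIII]{BHPV}, \cite[Section 12.K]{Be} and \cite{Huy}. Let $\Lambda$ be the K3 lattice, of signature $(3,19)$. A {\it root} is a class in $\Lambda$ of square $-2$. Consider marked K3 surfaces equipped with a Ricci-flat K\"ahler form $\omega_1$ and a holomorphic form $\omega_2+i\omega_3$, normalized so that the three squares $\omega_j^2$ agree.
\begin{itemize}
\item Such an object is determined, up to unique isomorphism, by the classes $[\omega_j]\in\Lambda_\bR$. A triple of classes occurs if and only if they are orthogonal, have equal positive squares, and are not all orthogonal to one root. The objects form a smooth family over the set of these triples.
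\item The triple orients the positive three-planes in $H^2$. Diffeomorphisms between K3 surfaces respect this orientation~\cite{Do1}.
\item For the K3 cover of an Enriques surface, the covering involution has eigenlattices
\[
\Lambda^+\cong U(2)\oplus E_8(-2),\qquad\Lambda^-\cong U\oplus U(2)\oplus E_8(-2),
\]
where $U$ is the unimodular hyperbolic plane. The holomorphic two-form is anti-invariant. All squares in $\Lambda^+$ are divisible by four, so $\Lambda^+$ contains no roots.
\end{itemize}

Let $(M,\omega)$ be a K3 or Enriques surface with a K\"ahler form. Let $X$ be its universal cover, identify $\Lambda$ with $H^2(X;\bZ)\cong H_2(X;\bZ)$, and let $a\in\Lambda_\bR$ be the class of the lift of $\omega$. Put $E=a^\perp$ in the K3 case and $E=\Lambda^-_\bR$ in the Enriques case. Let $\cP$ be the set of pairs $v=(v_2,v_3)$ in $E$ such that $(a,v_2,v_3)$ is a positively oriented triple as above. Write $X_v$ for the corresponding K3 surface.

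In the Enriques case, the involution of $\Lambda$ fixes $a$ and negates $v_2+iv_3$. It is therefore induced by a unique holomorphic involution $\iota_v$ of $X_v$, which preserves $\omega_1$. In the K3 case let $\iota_v$ be the identity.

The last assertion of the next lemma is known; see Tolman~\cite{To} for K3 surfaces and Li and Ning~\cite{LN} for Enriques surfaces.

\begin{lemma}\label{period.lem}
For every $v\in\cP$ the quotient $(X_v,\omega_1)/\iota_v$ is symplectomorphic to $(M,\omega)$, and $\iota_v$ is free in the Enriques case. Two K\"ahler K3 or Enriques surfaces are symplectomorphic if a diffeomorphism matches their K\"ahler classes.
\end{lemma}

\begin{proof}
The space $E$ has signature $(2,19)$ or $(2,10)$, so without the condition on roots the pairs $v$ form a connected manifold. A root orthogonal to $a$ has nonzero projection to $E$; in the Enriques case this is because $\Lambda^+$ has no roots. The roots therefore remove a locally finite union of submanifolds of codimension two, and $\cP$ is connected.

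By Yau's theorem and Moser's argument, $(M,\omega)$ is the quotient for one value of $v$. The involutions $\iota_v$ form a smooth family, so in the Enriques case they are all free. The class of $\omega_1$ is constant, so by Moser's argument all the quotients are symplectomorphic.

Finally, let $M\to M'$ be a diffeomorphism matching K\"ahler classes. Its lift marks the universal cover of $M'$ by $\Lambda$, compatibly with $a$, the involution and the orientation of positive three-planes. Hence $M'$ is also one of these quotients.
\end{proof}

\begin{prop}\label{K3exist.prop}
The manifolds in (ii) and (iii) of Theorem~\ref{main.thm} admit almost toric fibrations.
\end{prop}

\begin{proof}
We choose a convenient $v\in\cP$ and rotate: give $X_v$ the complex structure with holomorphic form $\omega_1+i\omega_2$ and K\"ahler form $\omega_3$. Its Picard lattice is $\Lambda\cap\{a,v_2\}^\perp$. Call a vector in a subspace of $\Lambda_\bR$ {\it generic} if every lattice vector orthogonal to it is orthogonal to the whole subspace. This excludes only countably many hyperplanes.

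Suppose $M$ is a K3 surface, and take $f$ in $(*)$ to be primitive. The subspace $\{a,f\}^\perp$ contains vectors of positive square. Choose a generic $v_2$ in it with $v_2^2=a^2$. A lattice vector orthogonal to $v_2$ lies in $\bR a+\bR f$, so $\Lambda\cap\{a,v_2\}^\perp=\bZ f$. In particular $v_2$ extends to a pair $v\in\cP$.

By Riemann--Roch, after changing the sign of $f$ if necessary, there is a pencil of curves of class $f$. Every curve has class a positive multiple of $f$. So the members of the pencil are reduced, irreducible, pairwise disjoint and of arithmetic genus one. Lemmas~\ref{cusp.lem} and~\ref{period.lem} finish this case.

Suppose $M$ is an Enriques surface. Write $\Lambda^-=U\oplus\Lambda'$, and let $e,f$ be a basis of $U$ with $e^2=f^2=0$ and $e\cdot f=1$. Choose $v_2$ generic in $\Lambda'_\bR$, and let $v_3$ be a positive multiple of $e+\sqrt2f$, both of square $a^2$. The lattice vectors orthogonal to $v_2$ form $U\oplus\Lambda^+$, and those also orthogonal to $v_3$ form $\Lambda^+$. Hence $v\in\cP$, after changing the sign of $v_2$ if necessary. The Picard lattice is $U\oplus(\Lambda^+\cap a^\perp)$, and its second summand is negative definite without roots.

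Let $me+nf+w$ be an effective root, with $w$ in the second summand. Then $2mn+w^2=-2$ and $n+\sqrt2m>0$. The case $m=0$ is impossible, since $w$ is not a root. If $m<0$, then $n\ge2$ and $2mn+w^2\le-4$, which is also impossible. So $f$ is positive on every effective root. It follows that $f$ is nef and defines an elliptic fibration \cite[Chapter 2]{Huy}, and that the fibers are reduced and irreducible.

The root $e-f$ has positive degree, so it is effective. It meets $f$ once, so it is the class of a section plus $k\ge0$ fibers. That section has square $-2-2k$, which forces $k=0$. It is the only curve in its class.

The involution $\iota_v$ is antiholomorphic for the rotated complex structure and acts by $-1$ on $U$. It therefore permutes the fibers and preserves the section. It has no fixed point on the section, so it acts freely on the base. The quotient fibers over $\bR P^2$, and Lemmas~\ref{cusp.lem} and~\ref{period.lem} apply again.
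\end{proof}

\subsection{Infranilmanifolds}

\begin{prop}\label{nilexist.prop}
The manifolds in (iv) and (v) of Theorem~\ref{main.thm} are Lagrangian torus bundles.
\end{prop}

\begin{proof}
Let $M=\Gamma\backslash N$. The lattice $\Gamma_0=\Gamma\cap N$ gives the Lie algebra $\fn$ a rational structure. If $\fl\subset\fn$ is a rational Lagrangian ideal, the cosets of $\exp\fl$ make $\Gamma_0\backslash N$ a Lagrangian torus bundle over a torus. The form $\omega$ is closed, so
\begin{equation}\label{closed.eq}
\omega([x,y],w)+\omega([w,x],y)+\omega(x,[w,y])=0\qquad(x,y,w\in\fn).
\end{equation}

Suppose the holonomy is trivial. If $\fn$ is abelian, the class $f\in\bigwedge^2\bZ^4$ in $(*)$ is decomposable, because $f\wedge f=0$. It defines a rational Lagrangian plane $\fl$. Otherwise $\fn$ is either the sum of the Heisenberg algebra and $\bR$, or the filiform algebra. Let $\fl$ be the center in the first case and $[\fn,\fn]$ in the second. In both cases $\fl$ is a rational ideal spanned by a commutator and a central element, so it is Lagrangian by \eqref{closed.eq}.

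Now suppose the holonomy is generated by an involution $\sigma$. It preserves $\omega$, so its eigenspaces $\fn^\pm$ are symplectic and $\omega$-orthogonal. If $\fn^+=0$, then $\fn$ is abelian and each element of $\Gamma-\Gamma_0$ has order two, which is excluded. So both eigenspaces are planes.

The subalgebra $\fn^+$ is nilpotent of dimension two, hence abelian. For $x,y\in\fn^-$ and $w\in\fn^+$, the last two terms of \eqref{closed.eq} add up to $\operatorname{tr}(\operatorname{ad}_w|_{\fn^-})\,\omega(x,y)=0$. Since $[x,y]\in\fn^+$, we get $[x,y]=0$. Thus $\fn^-$ is an abelian ideal containing $[\fn,\fn]$, and by nilpotency $\dim[\fn,\fn]\le1$. On $\fn/[\fn,\fn]$ the map $\sigma$ is rational, because it is induced by conjugation by any element of $\Gamma-\Gamma_0$. In particular $\fn^-$ is rational.

The group $\Gamma$ acts on $N/\exp\fn^-\cong\fn^+$ by a lattice $A$ of translations. An element $(n,\sigma)$ with $n\in\exp\fn^-$ has order two, so the kernel of $\Gamma\to A$ lies in $\Gamma_0$. Hence the map $\Gamma\to F$ factors through $A\cong\bZ^2$. Choose a primitive element $w\in A\subset\fn^+$ in the kernel of $A\to F$. It is the $\fn^+$-component of $\log\gamma_0$ for some $\gamma_0\in\Gamma_0$, so it is rational modulo $[\fn,\fn]$. Choose also a rational line $\ell\subset\fn^-$ containing $[\fn,\fn]$.

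Then $\fl=\ell\oplus\bR w$ is a rational, $\sigma$-invariant Lagrangian ideal. An element of $\Gamma$ that preserves a coset of $\exp\fl$ maps into $A\cap\bR w=\bZ w$, so it lies in $\Gamma_0$. Thus $\Gamma/\Gamma_0$ acts freely on the base of the bundle defined by $\fl$, and the bundle descends to $M$.
\end{proof}

\section{Classification of the total spaces}

\subsection{Positive forms on the base}

In this subsection and the next, $\pi:(M,\omega)\to B$ is an almost toric fibration over $S^2$ or $\bR P^2$. By Proposition~\ref{unique.prop}, near each node $b_\nu$ we can choose a coordinate $z$ in which the affine structure is given by $(p_1,p_2)$ in \eqref{pu.eq}. In particular the one-form $u$ is defined on a punctured neighborhood of each node.

The affine structure gives $T^*B_0$ a flat connection $\nabla$. In an affine chart, a one-form with values in $T^*B_0$ is written $\alpha=\alpha_1\otimes dp_1+\alpha_2\otimes dp_2$. It is closed when $d\alpha_1=d\alpha_2=0$.

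\begin{defn}
The form $\alpha$ is {\it admissible} if it is closed and, near each node $b_\nu$, equals $c_\nu\nabla u$ for some constant $c_\nu$. It is {\it positive} if
\[
q_\alpha(v):=\alpha_1(v)\,dp_1(v)+\alpha_2(v)\,dp_2(v)>0
\]
for every nonzero $v\in TB_0$.
\end{defn}

By \eqref{upos.eq}, $\nabla u$ is positive near the nodes. Hence $c_\nu>0$ for a positive admissible form.

\begin{lemma}\label{max.lem}
Suppose $B=S^2$. Let $\xi$ be a distributional one-form on $B_0$ that is locally the differential of a function which is convex in affine coordinates. Then $\xi=0$.
\end{lemma}

\begin{proof}
We first describe a neighborhood of a node. On each half-disk $\pm x_1\ge0$ choose a branch of $\log z$. The map $(p_1,p_2)$ is then continuous, with $p_1=x_1$ and $\partial p_2/\partial x_2=W_0>0$. On the line $x_1=0$ it does not depend on the branch. So for small $\delta$ the node has a neighborhood $R$ made of two rectangles
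\[
R^\pm=\{0\le\pm p_1\le\delta,\ |p_2|\le\delta\},
\]
glued by the identity along $p_1=0$. The node is the origin.

On the simply connected set $R^\pm-\{0\}$ the form $\xi$ has a continuous primitive $\psi^\pm$. It is convex on each segment $p_1=c\ne0$. Letting $c\to0$, we see that $\psi^\pm(0,\cdot)$ satisfies the convexity inequality for every triple of nonzero points of $[-\delta,\delta]$. Its difference quotients are therefore bounded near $0$, and it extends continuously to a convex function on $[-\delta,\delta]$.

The difference $\psi^+-\psi^-$ is constant on each half of the segment $p_1=0$. By continuity at $0$ the two constants agree, so $\xi$ has no period around the node. The loops around the nodes generate $H_1(B_0)$. Hence $\xi=d\psi$ for a locally convex function $\psi$ on all of $B_0$.

By convexity on the segments $p_1=c$, including $c=0$, the values of $\psi$ on $R-\{0\}$ are at most its maximum on the edges $|p_2|=\delta$. This holds at every node, so $\psi$ attains its supremum at a point of $B_0$. A convex function is constant near an interior maximum. Since $B_0$ is connected, $\psi$ is constant.
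\end{proof}

\begin{prop}\label{positive.prop}
There is a positive admissible form on $B_0$.
\end{prop}

\begin{proof}
For $\bR P^2$ we can work on the double cover, with the lifted coordinates at the nodes, and average the result. So let $B=S^2$, and use oriented affine charts.

Choose a Riemannian metric on $B_0$ that equals $q_{\nabla u}$ near the nodes, and let $S$ be its unit tangent bundle. Let $\widehat S$ be the compactification of $S$ by one point $\infty_\nu$ for each node. For admissible $\alpha$, the function $q_\alpha$ extends continuously to $\widehat S$, with value $c_\nu$ at $\infty_\nu$.

Suppose no admissible form is positive. The functions $q_\alpha$ then form a linear subspace of $C(\widehat S)$ that misses the open cone of positive functions. By the Hahn--Banach theorem there is a probability measure $\mu$ on $\widehat S$ with
\begin{equation}\label{HB.eq}
\int q_\alpha\,d\mu=0\qquad\text{for every admissible }\alpha .
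\end{equation}

In an affine chart let $\mu^{jk}$ be the push-forward to the base of the measure $dp_j(v)\,dp_k(v)\,\mu|_S$. We regard it as a distribution by means of the parallel area form $dp_1\wedge dp_2$. Lowering both indices with the area form gives a globally defined current $T=T_1\otimes dp_1+T_2\otimes dp_2$, where
\[
T_1=\mu^{22}dp_1-\mu^{12}dp_2,\qquad T_2=-\mu^{12}dp_1+\mu^{11}dp_2 .
\]
Its coefficient matrix is symmetric and positive semidefinite.

Every closed $\alpha$ with compact support in $B_0$ is admissible. For such $\alpha$,
\[
\int_{B_0}(\alpha_1\wedge T_2-\alpha_2\wedge T_1)=\int q_\alpha\,d\mu=0 .
\]
Taking $\alpha$ exact shows that $T$ is closed. The left side is then the Poincar\'e duality pairing between $H^1_c$ and $H^1$ with coefficients in the flat bundle $T^*B_0$, so $T$ is exact. That is, there is a distributional one-form $\xi=\xi_1dp_1+\xi_2dp_2$ on $B_0$ with $T_j=d\xi_j$.

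The symmetry of $T$ says that $\xi$ is closed. Its local primitives have Hessian $T\ge0$, so they are convex functions. Lemma~\ref{max.lem} gives $T=0$, and therefore $\mu(S)=0$.

Finally, apply \eqref{HB.eq} to $\alpha=\nabla(\chi_\nu u)$, where $\chi_\nu$ is a cut-off function equal to $1$ near $b_\nu$. We get $\mu(\{\infty_\nu\})=0$ for each $\nu$. Hence $\mu=0$, a contradiction.
\end{proof}

\subsection{Sphere or projective plane base}

\begin{thm}\label{tame.thm}
If $B=S^2$, then $\omega$ satisfies $(*)$ and tames a complex structure that makes $M$ a K3 surface. If $B=\bR P^2$, then $\omega$ tames a complex structure that makes $M$ an Enriques surface.
\end{thm}

We first build an approximately holomorphic two-form. Fix a positive admissible form $\alpha$. Choose $r\le1/8$ so small that the disks $|z|<4r$ about the nodes are disjoint and $\alpha=c_\nu\nabla u$ on them. Let $B'$ be the complement of the disks $|z|<2r$.

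Fix a small $\eps_0$. By Proposition~\ref{unique.prop} and Lemma~\ref{cut.lem}, we can identify the preimage of each disk $|z|\le3r$ with $X_{\eps_0}$, by a symplectomorphism that covers the identity for $|z|\ge2r$. The model section gives a Lagrangian section of $\pi$ over each annulus $2r\le|z|\le3r$.

These sections extend to a smooth section $s$ over $B'$. Indeed, the only obstruction lies in $H^2(B',\partial B';\pi_1(T^2))$, with local coefficients. By duality this group is a quotient of the coinvariants of $\bZ^2$ under the monodromy of the orientation-preserving loops. That monodromy group is $SL(2,\bZ)$, by Theorem~\ref{LS.thm} applied to $B$ or its double cover, so the coinvariants vanish.

Measure the angles over $B'$ from $s$. By \eqref{aa.eq},
\[
\omega=dp_1\wedge d\theta_1+dp_2\wedge d\theta_2+b(p)\,dp_1\wedge dp_2 ,
\]
where $b=0$ on the annuli.

For small $\eps$, replace the copy of $X_{\eps_0}$ at $b_\nu$ by $X_{\eps/c_\nu}$, gluing by the coordinates $(p,\theta)$. Call the result $(M_\eps,\omega_\eps)$. By Lemma~\ref{reglue.lem} it is symplectomorphic to $(M,\omega)$. On $M_\eps$ define
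\[
\Omega_\eps=\begin{cases}
\eps^{-1}(\alpha_1+i\eps\,d\theta_1)\wedge(\alpha_2+i\eps\,d\theta_2)&\text{over }B',\\[2pt]
c_\nu(\tilde\sigma_3-i\tilde\sigma_2)&\text{on }X_{\eps/c_\nu}.
\end{cases}
\]
The two expressions agree over the annuli, by \eqref{sf.eq}. Under a change of affine chart the pairs $(\alpha_j)$ and $(d\theta_j)$ transform by the same matrix, so $\Omega_\eps$ is multiplied by its determinant $\pm1$. Thus $\Omega_\eps$ is a closed complex two-form with values in the flat line bundle $\mathcal O$ pulled back from the orientation bundle of $B$. Its square vanishes except over the annuli $r\le|z|\le2r$. There the square and its derivatives are exponentially small.

\begin{lemma}\label{geom.lem}
Put $(\eta_1,\eta_2,\eta_3)=(\omega_\eps,\re\Omega_\eps,\im\Omega_\eps)$, and define $Q$ by $\eta_j\wedge\eta_k=Q_{jk}\,\omega_\eps^2$. The following hold for small $\eps$.
\begin{enumerate}
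\item The eigenvalues of $Q$ lie between two positive constants independent of $\eps$.
\item There is a metric $g_\eps$ for which the $\eta_j$ span the self-dual forms, and such that each point is the center of a unit coordinate ball on which $g_\eps$ is uniformly $C^3$-close to the Euclidean metric.
\item The volume of $g_\eps$, and the $C^2$ norms of $\Omega_\eps$ and $(\Omega_\eps\wedge\overline\Omega_\eps)^{-1}$, are bounded by a power of $1/\eps$. The $C^2$ norm of $\Omega_\eps^2$ is exponentially small.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $B'$ write $\alpha_j=\sum_kh_{jk}\,dp_k$ and $h'=(h_{12}-h_{21})/2$. Direct calculation gives
\[
Q=\begin{pmatrix}1&\eps b/2&h'\\ \eps b/2&\det h&0\\ h'&0&\det h\end{pmatrix}.
\]
The number $\det h-h'^2$ is the determinant of the symmetric part of $h$, which is positive because $\alpha$ is positive. Since $B'$ is compact, the first assertion holds over $B'$. On $X_{\eps/c_\nu}$ we have $Q=\operatorname{diag}(1,c_\nu^2,c_\nu^2)$ up to an exponentially small error, so it holds there too.

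Next we claim that each point is the center of a coordinate ball, of radius independent of $\eps$, on which the $C^3$ norms of the $\eta_j$ and of $(\omega_\eps^2)^{-1}$ are bounded by a power of $1/\eps$. There are three overlapping regions.
\begin{itemize}
\item Outside the disks $|z|<r/2$, use a fixed finite set of charts $(p,\theta)$ and Lemma~\ref{cut.lem}.
\item Where $|z|\le r$ and $\rho\ge1/2$, use $(y_1,y_2,\theta_1,\theta_2)$ with a bounded branch of $\varphi$. The form $\vartheta=d\theta_1-\frac\varphi{2\pi}d\theta_2+\vartheta'$ is bounded together with its derivatives. The function $W$ is $O(\lambda)$, has bounded derivatives, and has a positive lower bound.
\item The set $\rho\le1$ is a fixed compact subset of $P$, which we cover by a fixed finite atlas. The $\varpi_j$ depend affinely on $\lambda=O(|\log\eps|)$, and $\varpi_1^2$ is nondecreasing in $\lambda$.
\end{itemize}
This proves the claim.

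Since $Q$ is positive definite, there is a unique metric $g$ with volume form $\omega_\eps^2/2$ whose self-dual forms are spanned by the $\eta_j$. It is given by Urbantke's formula
\[
g(v,w)\,\omega_\eps^2=\pm\tfrac13(\det Q)^{-1/2}\sum_{j,k,l}\operatorname{sgn}(jkl)\,\iota_v\eta_j\wedge\iota_w\eta_k\wedge\eta_l .
\]
So $g$ and $g^{-1}$ obey bounds of the same kind in our charts. Put $g_\eps=\eps^{-2n}g$, with $n$ large and fixed. In each chart make a linear change of coordinates so that $g_\eps$ is Euclidean at the center. For $n$ large enough, the new unit ball lies in the old chart and the derivatives of $g_\eps$ of orders one to three are $O(\eps)$ on it. This proves the second assertion. The rescaling changes all other quantities by at most a power of $1/\eps$, which proves the third.
\end{proof}

\begin{lemma}\label{perturb.lem}
For small $\eps$ there is a smooth, closed, exponentially small complex two-form $\gamma$ with values in $\mathcal O$ such that $(\Omega_\eps+\gamma)^2=0$.
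\end{lemma}

\begin{proof}
Write $\Omega=\Omega_\eps$, and let $\|\cdot\|$ be the H\"older $C^{1,1/2}$ norm for $g_\eps$. A self-dual form $\zeta$ with values in $\mathcal O$ has a Hodge decomposition $\zeta=\zeta_0+d\beta+*d\beta$, with $\zeta_0$ harmonic and self-dual. Put $G\zeta=\zeta_0+2\,d\beta$. This form is closed, its self-dual part is $\zeta$, and
\[
d*G\zeta=2\,d\zeta,\qquad\|G\zeta\|_{L^2}\le\sqrt2\,\|\zeta\|_{L^2}.
\]
The interior Schauder estimate for $d+d^*$ holds with a uniform constant on the balls of Lemma~\ref{geom.lem}. Hence
\[
\|G\zeta\|\le C\bigl(\|\zeta\|+\|G\zeta\|_{L^2}\bigr)\le C'\bigl(1+\operatorname{vol}(g_\eps)^{1/2}\bigr)\|\zeta\| .
\]

We look for $\gamma=G(w\overline\Omega)$, with $w$ a complex function. Since $\Omega$ is self-dual, $\Omega\wedge\gamma=w\,\Omega\wedge\overline\Omega$. The equation $(\Omega+\gamma)^2=0$ becomes
\[
w=-\frac{\Omega^2}{2\,\Omega\wedge\overline\Omega}-\frac{G(w\overline\Omega)^2}{2\,\Omega\wedge\overline\Omega}.
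\]
By Lemma~\ref{geom.lem}, the first term on the right has norm at most $e^{-\delta/\eps}$ for some $\delta>0$. The second comes from a bilinear map of norm at most $\eps^{-m}$ for some $m$. For small $\eps$ the right side is therefore a contraction of the ball $\|w\|\le2e^{-\delta/\eps}$. Its fixed point gives an exponentially small solution $\gamma$ of class $C^{1,1/2}$.

This solution satisfies the first-order system
\[
d\gamma=0,\qquad d*\gamma=-d\Bigl(\frac{\Omega^2+\gamma^2}{\Omega\wedge\overline\Omega}\,\overline\Omega\Bigr).
\]
Because $\gamma$ is small compared with $\Omega$, the symbol of the linearization is close to that of $d+d^*$ and so is injective. Elliptic regularity shows that $\gamma$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tame.thm}]
Let $\Omega'=\Omega_\eps+\gamma$. By Lemmas~\ref{geom.lem} and~\ref{perturb.lem}, for small $\eps$ the wedge product is positive definite on the span of $\omega_\eps$, $\re\Omega'$ and $\im\Omega'$. In particular
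\[
d\Omega'=0,\qquad\Omega'^2=0,\qquad\Omega'\wedge\overline{\Omega'}>0 .
\]
The kernel of such a form is the $(0,1)$ tangent bundle of an integrable complex structure $J$, for which $\Omega'$ is holomorphic. The kernel does not depend on the sign of $\Omega'$, so $J$ is globally defined.

The $(1,1)$ part of $\omega_\eps$ is its component orthogonal to $\re\Omega'$ and $\im\Omega'$ under the wedge product. It has positive square, so it is a definite Hermitian form. Hence $\omega_\eps$ tames $J$ or $-J$. We transport this complex structure to $(M,\omega)$.

If $B=S^2$, then $M$ is simply connected and has a holomorphic two-form without zeros, so it is a K3 surface. The section over $B'$ and the model sections together form a sphere that meets a fiber once, transversely. So the fiber class is nonzero and gives $(*)$. If $B=\bR P^2$, the double cover of $M$ is a K3 surface for the same reason, so $M$ is an Enriques surface.
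\end{proof}

The passage from tamed to K\"ahler is known \cite{LZ,LN}. We include the short argument.

\begin{lemma}\label{kahler.lem}
A symplectic form $\omega$ that tames the complex structure $J$ of a K3 or Enriques surface is K\"ahler for some complex structure of the same kind.
\end{lemma}

\begin{proof}
On a K3 surface write $[\omega]=\kappa+[\re\Theta]$, where $\kappa$ has type $(1,1)$ and $\Theta$ is a holomorphic two-form, possibly zero. The form $\omega-\re\Theta$ also tames $J$. So $\kappa$ has positive square, is positive on every curve, and pairs positively with a K\"ahler class. These conditions imply that $\kappa$ is a K\"ahler class \cite[Chapter 8]{Huy}.

Let $\omega_\kappa$ be its Ricci-flat representative. The form $\omega_\kappa+\re\Theta$ is parallel and self-dual, so it is K\"ahler for a rotated complex structure. It is cohomologous to $\omega$, and both forms tame $J$. Moser's argument applies to the segment between them.

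For an Enriques surface, argue on the K3 cover. There $\Theta=0$, since $[\omega]$ is invariant and holomorphic two-forms are anti-invariant. The form $\omega_\kappa$ is invariant by uniqueness, so the segment descends.
\end{proof}

\subsection{Torus or Klein bottle base}

Lagrangian bundles over these surfaces were classified up to fiber-preserving symplectomorphism by Mishachev~\cite{Mi} and Kozlov~\cite{Ko}. We need only the description of the bases. Every integral affine two-torus is the quotient of $\bR^2$ by a group of maps
\begin{equation}\label{torus.eq}
(p_1,p_2)\mapsto(p_1+ktp_2+s,\ p_2+t),
\end{equation}
where $s,t$ depend on the map and the real number $k$ does not~\cite{Mi}.

\begin{prop}\label{nil.prop}
The total space of a Lagrangian torus bundle over a torus or Klein bottle is symplectomorphic to an infranilmanifold with holonomy of order at most two and an invariant form.
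\end{prop}

\begin{proof}
Suppose first that $B$ is a torus. By \eqref{torus.eq}, the closed forms $e^1=dp_1-kp_2\,dp_2$ and $e^2=dp_2$ are a global coframe on $B$. A {\it connection} is a $T^*B$-valued one-form $\sum\vartheta_j\otimes dp_j$ on $M$ such that each $\vartheta_j-d\theta_j$ is locally pulled back from $B$. Connections exist by a partition of unity.

Write a connection as $e^3\otimes e^1+e^4\otimes e^2$, so that $e^3=\vartheta_1$ and $e^4=\vartheta_2+kp_2\vartheta_1$. Then $e^1,\dots,e^4$ is a global coframe on $M$, and
\begin{gather*}
de^3=F_3\,e^1\wedge e^2,\qquad de^4=k\,e^2\wedge e^3+F_4\,e^1\wedge e^2,\\
\omega=e^1\wedge e^3+e^2\wedge e^4+b\,e^1\wedge e^2
\end{gather*}
for functions $F_3,F_4,b$ on $B$. By adding one-forms from $B$, first to $e^3$ and then to $e^4$, we make $F_3$ and $F_4$ constant. The displayed form is symplectic for every function $b$, so by Moser's argument we may replace $b$ by its mean.

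The coframe now has constant structure coefficients, and they define a nilpotent Lie algebra. So the universal cover of $M$ is the corresponding group $N$, the $e^j$ are left-invariant, and $\pi_1(M)$ acts by left translations.

Suppose $B$ is a Klein bottle. Pull the bundle back to the orientable double cover, and let $\sigma$ be the covering involution. The span of $e^1,e^2$ consists of all one-forms on the torus whose coefficients are polynomials in $p$, since a bounded polynomial is constant. It is therefore preserved by $\sigma$.

The curvature $\sum d\vartheta_j\otimes dp_j$ of a connection equals $(e^1\wedge e^2)\otimes(F_3e^1+F_4e^2)$. So the connections with constant $F_3,F_4$ form a convex $\sigma$-invariant set, and averaging gives one that is fixed by $\sigma$. For this connection $\sigma$ preserves the span of $e^3,e^4$ and the form $e^1\wedge e^3+e^2\wedge e^4$. The remaining term $b\,e^1\wedge e^2$ descends to the Klein bottle, where it is exact, and Moser's argument removes it.

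The lifts of $\sigma$ to $N$ preserve the space of left-invariant one-forms, so they lie in $N\rtimes\operatorname{Aut}(N)$. Hence $M$ is an infranilmanifold with holonomy of order at most two.
\end{proof}

\subsection{Symplectomorphism classification}

\begin{proof}[Proof of Theorem~\ref{main.thm}]
Li, Min and Ning \cite[Theorem 3]{LMN} prove that a symplectic form on one of the manifolds in (i) admits an almost toric fibration if and only if $c_1\cdot[\omega]>0$. The manifolds in (ii)--(v) admit almost toric fibrations by Propositions~\ref{K3exist.prop} and~\ref{nilexist.prop}.

Conversely, let $(M,\omega)\to B$ be almost toric, and apply Theorem~\ref{LS.thm}. If $B$ has boundary, we are in case (i). If $B$ is $S^2$ or $\bR P^2$, we are in case (ii) or (iii), by Theorem~\ref{tame.thm} and Lemma~\ref{kahler.lem}. Otherwise Proposition~\ref{nil.prop} applies. The fundamental group of a fiber then injects into $\pi_1(M)$, because $B$ is aspherical. So when $M=T^4$ the fiber class is nonzero, and $(*)$ holds.

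Now let $\phi:M\to M'$ be a diffeomorphism with $\phi^*[\omega']=[\omega]$. The five cases involve different smooth manifolds, so $M$ and $M'$ belong to the same case. In case (i), cohomologous symplectic forms are diffeomorphic, by work of Lalonde and McDuff and of Li and Liu; see \cite{Mc,LL,Li}. Cases (ii) and (iii) follow from Lemma~\ref{period.lem}.

In cases (iv) and (v) we use the rigidity theorem of Lee and Raymond~\cite{LR}: every isomorphism between fundamental groups of infranilmanifolds is induced by an affine diffeomorphism, one that lifts to a group isomorphism followed by a left translation. So $\phi$ is homotopic to a diffeomorphism that preserves invariant forms, and we may assume that $\omega$ and $\omega'$ are cohomologous invariant forms on $M$. The square of $(1-t)\omega+t\omega'$ is invariant and has nonzero integral, so it vanishes nowhere. Moser's argument gives a symplectomorphism.
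\end{proof}

\begin{proof}[Proof of Corollary~\ref{def.cor}]
By Theorem~\ref{main.thm} the forms are K\"ahler. Complex K3 surfaces form one deformation class, and so do Enriques surfaces~\cite{BHPV}. All of them admit K\"ahler forms. By Kodaira--Spencer stability and convexity, these forms can be chosen continuously along a path of complex structures, with prescribed endpoints.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{class.cor}]
On the K3 surface, each class of positive square is the first member of a positively oriented triple as in Section~\ref{K3.sec}. These triples form a connected set, so the class is K\"ahler for some complex structure on the given manifold. An Enriques surface can be deformed to one without $(-2)$-curves, whose K\"ahler cone is a component of the positive cone~\cite{BHPV}. The conjugate complex structure gives the other component. On an infranilmanifold each class has an invariant representative, by Nomizu's theorem~\cite{No} and averaging over the holonomy. This representative is symplectic when the square of the class is nonzero. Now apply Theorem~\ref{main.thm}.
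\end{proof}

\subsection{Other classifications}

{\sc Fiber-preserving symplectomorphism:} Theorem~\ref{main.thm} classifies total spaces, and a total space does not determine its fibration even when there are no singular fibers. On $\bR^4/\bZ^4$ consider
\[
dx_1\wedge d\theta_1+4\,dx_2\wedge d\theta_2\quad\text{and}\quad
2\,dx_1\wedge d\theta_1+2\,dx_2\wedge d\theta_2+dx_1\wedge dx_2 .
\]
Both forms have elementary divisors $(1,4)$, so they differ by an element of $GL(4,\bZ)$. Projection to $(x_1,x_2)$ is a Lagrangian fibration for each. The bases are $\bR^2/(\bZ\oplus4\bZ)$ and $\bR^2/(2\bZ\oplus2\bZ)$, which are not isomorphic as integral affine tori. So the conjecture attributed to Mishachev in \cite[Section 6.4]{LS} is false in the form stated there.

\medskip
\noindent{\sc Nodal slides:} We do not decide whether two almost toric fibrations of one symplectic K3 surface with the same fiber class are related by nodal slides and a symplectomorphism. This is a question about the moduli space of affine spheres studied in \cite{KS}. For two toric fibrations of one closed four-manifold, the analogous statement was proved by Schmitz~\cite{Sch}.

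\medskip
\noindent{\sc Arbitrary symplectic forms:} We also do not decide whether the K3 surface has a symplectic form that is not K\"ahler. Theorem~\ref{main.thm} shows that no such form can be constructed from an almost toric base.

\end{document}
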